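\documentclass[11pt,reqno]{amsart}
\usepackage{mathtools, amsfonts, amssymb, amsthm, enumerate, url}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\GHZ}{GHZ}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\maxcut}{maxcut}
\DeclareMathOperator{\tns}{\textsc{tns}}
\newcommand{\arank}{\widetilde{\rank}}

\begin{document}
\title{Asymptotic ranks of tensors and tensor networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A generic $n \times \dots \times n$ tensor of order $d$ has rank at least $n^{d-1}/d$, whereas flattening it into a matrix certifies only $n^{\lfloor d/2 \rfloor}$. The higher-order form of Strassen's asymptotic rank conjecture predicts that this gap disappears under Kronecker powers. We prove this for almost every such tensor of even order. In fact we show that \emph{every} tensor has asymptotic rank at most the square root of the dimension of its ambient space. In the language of $G$-ranks, Kronecker powers have low $G$-rank when $G$ is the complete graph $K_d$, and a tensor of $K_d$-rank $(r,\dots,r)$ turns out to have tensor rank at most $r^{d^2/4+o(1)}$, which is optimal for even $d$. In particular, the exponent per edge of $K_d$ is below $2/3$ for all $d \ge 5$ and tends to $1/2$, answering a question of Christandl, Vrana, and Zuiddam. Furthermore, we determine the exponent of the odd cycle $C_d$ to within $1/(d+1)$. The main new tool is an inequality for direct sums that are direct at only some of the vertices. It allows us to carry the method behind the bound $\omega \le 9/4$ for matrix multiplication from three vertices to any number.
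\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Many problems in computing and physics come with a product structure. One is given a function $f(x_1,\dots,x_d)$ of $d$ discrete variables, i.e., a $d$-tensor, and has to work with $N$ independent copies of it,
\[
f^{\boxtimes N}(x_1,\dots,x_d) = \prod_{k=1}^N f(x_{1k},\dots,x_{dk}),
\]
where each $x_i$ is now a string of $N$ values. Matrix multiplication, convolutions on product domains, and repeated preparations of an entangled state are all of this form. Their cost is governed by the rank of $f^{\boxtimes N}$, the least number of separable functions that add up to it, and thus by the \emph{asymptotic rank}
\[
\arank(f) = \lim_{N \to \infty} \rank(f^{\boxtimes N})^{1/N}.
\]
Splitting the variables into two groups flattens $f$ into a matrix, and the rank of that matrix is a lower bound for $\arank(f)$. The \emph{asymptotic rank conjecture} asserts that the best of these lower bounds is exact. Strassen \cite{Str94} proposed it for a class of $3$-tensors, and it has since been considered for all tensors and all orders \cite{BCS, CHNVZ, KM, WZ}. For an $n \times \dots \times n$ tensor it predicts $\arank(f) \le n^{\lfloor d/2 \rfloor}$. We will prove this bound for every even $d$.

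Our results can be phrased in terms of the $G$-ranks of Ye and Lim \cite{YL}. They attach a notion of rank to each graph $G$ and observe that one and the same tensor may be expensive for one graph and cheap for another. For instance, $f$ has $C_3$-rank at most $(r,r,r)$ if it is a \emph{matrix product state} (\textsc{mps}),
\begin{equation}\label{eq:mps}
f(x,y,z) = \sum_{i,j,k=1}^{r} \varphi_{ij}(x) \psi_{jk}(y) \theta_{ki}(z),
\end{equation}
and $K_4$-rank at most $(r,\dots,r)$ if it is a \emph{complete graph tensor network state} (\textsc{ctns}),
\begin{equation}\label{eq:ctns}
f(x,y,z,w) = \sum_{i,j,k,l,m,n=1}^{r} \varphi_{ijk}(x) \psi_{ilm}(y) \theta_{jln}(z) \pi_{kmn}(w).
\end{equation}
Every tensor is cheap for a star graph, wherever the center is placed \cite[Theorem~6.5]{YL}. Using different centers for different copies, we see that $f^{\boxtimes N}$ is cheap for the complete graph. The difficulty lies in converting $G$-rank back into tensor rank.

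The conversion rate is the \emph{exponent} $\omega(G)$: the largest tensor rank of a function of $G$-rank at most $(r,\dots,r)$ is $r^{\omega(G)+o(1)}$. For \eqref{eq:mps} this is the exponent $\omega$ of matrix multiplication. Christandl, Vrana, and Zuiddam \cite{CVZ1} showed that the exponent per edge, $\omega(K_d)/\binom{d}{2}$, is at most $0.773$ for $d \ge 4$. They asked whether it is below $2/3$ for some $d$, i.e., whether a complete graph can outperform the triangle even if $\omega = 2$. Our main results are:
\begin{itemize}
\item every $T \in \mathbb{C}^{n_1 \times \dots \times n_d}$ has $\arank(T) \le \sqrt{n_1 \cdots n_d}$ (Theorem~\ref{thm:sqrt}), and so the asymptotic rank conjecture holds for almost every $n \times \dots \times n$ tensor of even order (Corollary~\ref{cor:arc});
\item $\omega(K_d) \le d^2/4$, with equality for even $d$, and so the question in \cite{CVZ1} has an affirmative answer for every $d \ge 5$ (Theorem~\ref{thm:Kd});
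\item $d - 1 \le \omega(C_d) \le d - 1 + 1/(d+1)$ for odd $d$ (Theorem~\ref{thm:Cd}).
\end{itemize}
For example, the $r^6$ separable terms in \eqref{eq:ctns} can always be traded for $r^{4+o(1)}$ others, and in general not for fewer than $r^4$.

Table~\ref{tab:bounds} compares these with the best bounds known to us. Strassen \cite{Str88} proved that $\arank(T) \le n^{2\omega/3}$ for $3$-tensors. Brand et al.\ \cite{BCK} recast his proof in terms of stars and complete graphs, as above, and obtained $n^{(d-1)\omega/3}$ for $d$-tensors, along with a slight improvement of \cite{CVZ1}. Odd cycles were studied in \cite{BCZ, CZ}, where the bounds involve the dual exponent $\alpha$ of matrix multiplication and approach $d-1$ only if $\omega = 2$. More recently, OpenAI \cite{OpenAI} proved that $\omega \le 9/4$, and covering $K_d$ by triangles then gives $3/4$ per edge. No covering by triangles can give less than $2/3$.

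\begin{table}[h!]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|l|l|l}
\emph{Quantity} & \emph{Flattening bound} & \emph{Earlier upper bound} & \emph{This article} \\ \hline
$\max_T \log_n \arank(T)$ & $\lfloor d/2 \rfloor$ & $\frac34 (d-1)$ & $d/2$ \\
$\omega(K_4)$ & $4$ & $4.5$ & $4$ \\
$\omega(K_d)$ & $\lfloor d^2/4 \rfloor$ & $\frac34 \binom{d}{2}$ & $d^2/4$ \\
$\omega(C_d)$, $d$ odd & $d-1$ & $d - \alpha - O(1/d)$ & $d - 1 + \frac{1}{d+1}$
\end{tabular}
\bigskip
\caption{Bounds for asymptotic ranks. The third column uses $\omega \le 9/4$.}
\label{tab:bounds}
\end{table}

We owe much to \cite{OpenAI}.\footnote{Our accounts of the preprints \cite{BCK} and \cite{OpenAI} are from memory, and we have not surveyed the work that builds on \cite{OpenAI}. No proof in this article depends on either of them.} The plan of evaluating spectral points on polynomial multiplication is taken from there, and so are, in essence, the three-vertex cases of Lemma~\ref{lem:vertex}, Theorem~\ref{thm:sum}, and Lemmas~\ref{lem:concave} and \ref{lem:cut}. We claim no novelty for $d = 3$. This includes the weighted case, which yields $\alpha \ge 1/2$ and which we believe others have noticed. The obstacle for $d \ge 4$ is that the three-vertex construction becomes too costly when it has to act at several vertices at once. We act at one vertex at a time, with auxiliary tensors chosen so that their unknown costs cancel (Section~\ref{sec:calculus}). We then multiply $d-1$ polynomials instead of two, and let every vertex take its turn as the output. The outcome is a single quadratic inequality (Section~\ref{sec:edge}), from which the results in Sections~\ref{sec:low}--\ref{sec:mps} follow quickly. The only outside result needed for the three main theorems is Strassen's duality, Theorem~\ref{thm:strassen}.

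\section{Tensor network states and graph tensors}\label{sec:tns}

Fix $d \ge 2$. A \emph{tensor} is an element $T \in \mathbb{V}_1 \otimes \dots \otimes \mathbb{V}_d$, where the $\mathbb{V}_i$ are finite-dimensional complex vector spaces. We refer to the elements of $V = \{1,\dots,d\}$ as \emph{vertices}. If a tensor is specified at only some of the vertices, then the remaining ones carry the space $\mathbb{C}$. Standard basis vectors are denoted by $e_h$.

Given a second tensor $T' \in \mathbb{V}'_1 \otimes \dots \otimes \mathbb{V}'_d$, we have the \emph{direct sum} and the \emph{Kronecker product}
\[
T \oplus T' \in \bigotimes_{i=1}^d (\mathbb{V}_i \oplus \mathbb{V}'_i), \qquad
T \boxtimes T' \in \bigotimes_{i=1}^d (\mathbb{V}_i \otimes \mathbb{V}'_i),
\]
both again of order $d$. We say that $T'$ is a \emph{restriction} of $T$, and write $T' \le T$, if $T' = (A_1 \otimes \dots \otimes A_d) T$ for some linear maps $A_i : \mathbb{V}_i \to \mathbb{V}'_i$. We write $T' \cong T$ if each is a restriction of the other.

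For $S \subseteq V$ with $|S| \ge 2$ and $m \in \mathbb{N}$, the \emph{GHZ state} on $S$ is
\[
\GHZ_S(m) \coloneqq \sum_{h=1}^m \bigotimes_{i \in S} e_h .
\]
Thus $\rank(T) \le m$ if and only if $T \le \GHZ_V(m)$. If $\zeta$ is a primitive $m$th root of unity, then
\begin{equation}\label{eq:fourier}
\sum_{\substack{y \in (\mathbb{Z}/m)^S \\ \sum_i y_i = 0}} \; \bigotimes_{i \in S} e_{y_i}
= \frac{1}{m} \sum_{h=1}^m \bigotimes_{i \in S} \Bigl( \sum_{y \in \mathbb{Z}/m} \zeta^{hy} e_y \Bigr) \cong \GHZ_S(m).
\end{equation}

\begin{definition}[Graph tensor and exponent]\label{def:graph}
Let $G = (V,E)$ be a graph with weights $r_e \in \mathbb{N}$, $e \in E$. Its \emph{graph tensor} $T_G(r)$ is the Kronecker product of the tensors $\GHZ_e(r_e)$ over all $e \in E$. A single number $r$ stands for equal weights. The \emph{exponent} of $G$ is
\[
\omega(G) \coloneqq \log_2 \arank\bigl(T_G(2)\bigr).
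\]
\end{definition}

In \cite[Definition~2.1]{YL} a tensor network state is obtained by placing a tensor at each vertex and contracting along the edges. The tensor at vertex $i$ is the same thing as a linear map $\bigotimes_{e \ni i} \mathbb{C}^{r_e} \to \mathbb{V}_i$, and the contraction is the image of $T_G(r)$ under these maps (cf.\ \cite{LQY}). So the set of tensors of $G$-rank at most $r$ is
\[
\tns(G; r; \mathbb{V}_1,\dots,\mathbb{V}_d) = \{ T \in \mathbb{V}_1 \otimes \dots \otimes \mathbb{V}_d : T \le T_G(r) \}.
\]
Since $T_G(2)^{\boxtimes N} \le T_G(r) \le T_G(2)^{\boxtimes (N+1)}$ for $2^N \le r \le 2^{N+1}$, Definition~\ref{def:graph} agrees with the description of $\omega(G)$ in Section~\ref{sec:intro}.

For $S \subseteq V$, let $\flat_S(T)$ be $T$ regarded as a matrix in $\bigl(\bigotimes_{i \in S} \mathbb{V}_i\bigr) \otimes \bigl(\bigotimes_{i \notin S} \mathbb{V}_i\bigr)$. Its rank is at most $\rank(T)$ and is multiplicative under Kronecker products. Hence
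\begin{equation}\label{eq:flat}
\arank(T) \ge \rank\bigl(\flat_S(T)\bigr).
\end{equation}
The rank of $\flat_S(T_G(r))$ is the product of the weights of the edges that leave $S$. Writing $\maxcut(G)$ for the largest number of edges that leave a subset of $V$, we get
\begin{equation}\label{eq:maxcut}
\omega(G) \ge \maxcut(G).
\end{equation}

\section{Calculus of spectral points}\label{sec:calculus}

We will not construct rank decompositions directly. Instead we bound every quantity that could obstruct their existence.

\begin{definition}
A \emph{spectral point} is a function $F$ from tensors of order $d$ to $[0,\infty)$ such that
\[
F(T \oplus T') = F(T) + F(T'), \qquad F(T \boxtimes T') = F(T)F(T'), \qquad F\bigl(\GHZ_V(1)\bigr) = 1,
\]
and $F(T') \le F(T)$ whenever $T' \le T$.
\end{definition}

The following is due to Strassen \cite{Str88}; see \cite{CVZ2, WZ} for accounts that cover all orders.

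\begin{theorem}[Strassen duality]\label{thm:strassen}
For every nonzero tensor $T$, $\arank(T)$ is the maximum of $F(T)$ over all spectral points $F$.
\end{theorem}

From now on $F$ is an arbitrary spectral point. Clearly $1 \le F(T) \le \rank(T)$ for $T \ne 0$.

\begin{lemma}[GHZ exponents]\label{lem:gamma}
For each $S \subseteq V$ with $|S| \ge 2$ there is a $\gamma(S) \in [0,1]$ such that $F(\GHZ_S(m)) = m^{\gamma(S)}$ for all $m \in \mathbb{N}$. Moreover $\gamma(V) = 1$.
\end{lemma}
\begin{proof}
The function $\varphi(m) = F(\GHZ_S(m))$ is nondecreasing and multiplicative, with $1 \le \varphi(m) \le m$. If $2^k \le m^N < 2^{k+1}$, then $\varphi(2)^k \le \varphi(m)^N \le \varphi(2)^{k+1}$. Letting $N \to \infty$ gives the claim with $\gamma(S) = \log_2 \varphi(2)$. For $S = V$, additivity gives $\varphi(m) = m$.
\end{proof}

We call $p_{ij} \coloneqq \gamma(\{i,j\})$ the \emph{edge exponents} of $F$ and set $p_{ii} \coloneqq 0$. By multiplicativity and Theorem~\ref{thm:strassen},
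\begin{equation}\label{eq:omega}
F\bigl(T_G(r)\bigr) = \prod_{e \in E} r_e^{p_e}, \qquad \omega(G) = \max_F \sum_{e \in E} p_e .
\end{equation}

Suppose that each $\mathbb{V}_i$ is written as a direct sum of subspaces and that each subspace is given an integer \emph{weight}. Adding weights over the $d$ vertices splits a tensor into components $T^{(w)}$ of total weight $w \in \mathbb{Z}$. The next lemma is standard.

\begin{lemma}[Degeneration]\label{lem:degen}
If $T^{(w)} = 0$ for all $w < 0$, then $F(T) \ge F(T^{(0)})$.
\end{lemma}
\begin{proof}
For $\varepsilon \ne 0$, scaling each subspace of weight $w$ by $\varepsilon^w$ shows that $T(\varepsilon) \coloneqq \sum_{w=0}^W \varepsilon^w T^{(w)} \le T$, where $W$ bounds the total weights. Now $T(\varepsilon)^{\boxtimes N}$ is a polynomial in $\varepsilon$ of degree at most $NW$. Its constant term $(T^{(0)})^{\boxtimes N}$ is a linear combination of its values at $NW+1$ nonzero points, hence a restriction of their direct sum. So $F(T^{(0)})^N \le (NW+1) F(T)^N$, and we let $N \to \infty$.
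\end{proof}

\begin{definition}[Partial direct sum]
Let $S \subseteq V$ with $|S| \ge 2$. We say that $T$ is an \emph{$S$-sum} of $T_1,\dots,T_M$ if there are decompositions $\mathbb{V}_i = \mathbb{V}_{i,1} \oplus \dots \oplus \mathbb{V}_{i,M}$, $i \in S$, such that
\[
T = T_1 + \dots + T_M, \qquad T_h \in \Bigl(\bigotimes_{i \in S} \mathbb{V}_{i,h}\Bigr) \otimes \Bigl(\bigotimes_{i \notin S} \mathbb{V}_i\Bigr).
\]
\end{definition}

A $V$-sum is an ordinary direct sum. An $\{i,j\}$-sum is a block diagonal matrix whose entries are tensors on the other $d-2$ vertices. Informally, the vertices in $S$ know the label $h$ and the others do not. We now show how one more vertex may learn it. This uses up a GHZ state on the enlarged set but gives back a GHZ state of about the same size on $S$. The case $d = 3$ and the quadratic weights are from \cite{OpenAI}; weights of this kind go back to \cite{Str87}.

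\begin{lemma}[Adding a vertex]\label{lem:vertex}
Let $T$ be an $S$-sum of $T_1,\dots,T_M$ and let $v \in V \setminus S$. Let $T' = \sum_{h=1}^M T_h \boxtimes e_h$, with $e_h$ placed at $v$, so that $T'$ is an $(S \cup \{v\})$-sum of copies of $T_1,\dots,T_M$. Then, with $c = d^2+2$,
\[
c \, M^{\gamma(S \cup \{v\})} F(T) \ge M^{\gamma(S)} F(T').
\]
\end{lemma}
\begin{proof}
We may assume that $S = \{1,\dots,s\}$. Let $L = cM$ and $U = \{-sM, \dots, sM\}$. Consider
\[
\Theta \coloneqq \sum_{g,h=1}^M \; \sum_{\substack{u \in U^s \\ u_1 + \dots + u_s = 2(h-g)}} T_h \boxtimes (e_{u_1} \otimes \dots \otimes e_{u_s} \otimes e_g),
\]
where $e_{u_i}$ is placed at vertex $i$ and $e_g$ at vertex $v$.

We first show that $\Theta \le T \boxtimes \GHZ_{S \cup \{v\}}(L)$. Take the GHZ state in the form on the left of \eqref{eq:fourier}. Leave the factors $\mathbb{V}_i$ untouched and act on the factors $\mathbb{C}^L$ as follows, all congruences being modulo $L$:
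\begin{align*}
e_y &\mapsto \sum\nolimits_{u \in U,\; u - 2h \equiv y} e_u && \text{at vertex $1$, on the summand $\mathbb{V}_{1,h} \otimes \mathbb{C}^L$},\\
e_y &\mapsto \sum\nolimits_{u \in U,\; u \equiv y} e_u && \text{at vertices $2,\dots,s$},\\
e_y &\mapsto \sum\nolimits_{1 \le g \le M,\; 2g \equiv y} e_g && \text{at vertex $v$}.
\end{align*}
In the image, the term indexed by $(g,h,u)$ has coefficient one if $u_1 + \dots + u_s - 2(h-g) \equiv 0$ and zero otherwise. As $\lvert u_1 + \dots + u_s - 2(h-g) \rvert \le s^2 M + 2M < L$, the congruence is an equality. So the image is $\Theta$.

Next we assign weights. Give $\mathbb{V}_{1,h} \otimes e_u$ the weight $hu - h^2$, give $\mathbb{V}_{i,h} \otimes e_u$ the weight $hu$ for $i = 2,\dots,s$, and give $\mathbb{V}_v \otimes e_g$ the weight $g^2$. All other spaces have weight zero. The term of $\Theta$ indexed by $(g,h,u)$ has total weight
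\[
h(u_1 + \dots + u_s) - h^2 + g^2 = 2h(h-g) - h^2 + g^2 = (h-g)^2.
\]
This is nonnegative and vanishes exactly when $g = h$. Hence
\[
\Theta^{(0)} = T' \boxtimes Z, \qquad Z \coloneqq \sum_{\substack{u \in U^s \\ u_1 + \dots + u_s = 0}} e_{u_1} \otimes \dots \otimes e_{u_s}.
\]

Finally, $Z \ge \GHZ_S(M)$. Indeed, keep only the indices $0,\dots,M-1$ at the vertices $1,\dots,s-1$. Every choice of these determines exactly one $u_s \in U$. Sending $e_{u_s}$ to $e_{u_s \bmod M}$ then produces the left side of \eqref{eq:fourier} with $m = M$. By Lemmas~\ref{lem:gamma} and \ref{lem:degen},
\[
F(T) \, L^{\gamma(S \cup \{v\})} \ge F(\Theta) \ge F(T')F(Z) \ge F(T') \, M^{\gamma(S)},
\]
and it remains to note that $c^{\gamma(S \cup \{v\})} \le c$.
\end{proof}

One might try to hand the index $g$ to two new vertices at once. That would call for a tensor like $\sum_{u_1 + u_2 + 2g = 0} e_{u_1} \otimes e_{u_2} \otimes e_g \otimes e_g$, which has a flattening of rank about $M^2$ and so cannot be obtained from a GHZ state of size $O(M)$. Proceeding one vertex at a time avoids this. Although we know nothing about the intermediate exponents $\gamma$, the state returned by each step pays for the state used up in the step before.

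\begin{theorem}[Partial direct sum inequality]\label{thm:sum}
Let $T$ be an $S$-sum of $T_1,\dots,T_M$ and suppose $\gamma = \gamma(S) > 0$. Then
\[
F(T)^{1/\gamma} \ge F(T_1)^{1/\gamma} + \dots + F(T_M)^{1/\gamma}.
\]
\end{theorem}
\begin{proof}
Choose $S = S_0 \subset S_1 \subset \dots \subset S_k = V$, adding one vertex at each step, and apply Lemma~\ref{lem:vertex} $k$ times. The last tensor obtained is $T_1 \oplus \dots \oplus T_M$. The exponents telescope:
\[
\sum_{j=0}^{k-1} \bigl(\gamma(S_j) - \gamma(S_{j+1})\bigr) = \gamma - 1.
\]
By additivity of $F$,
\begin{equation}\label{eq:weak}
F(T) \ge c^{-d} M^{\gamma - 1} \sum_{h=1}^M F(T_h) \ge c^{-d} M^{\gamma} \min_h F(T_h).
\end{equation}

Now $T^{\boxtimes N}$ is an $S$-sum of the tensors $T_{h_1} \boxtimes \dots \boxtimes T_{h_N}$. Fix nonnegative integers with $N_1 + \dots + N_M = N$. Projecting at the vertices in $S$, we may keep only those summands in which each $T_h$ occurs $N_h$ times. They all have the same value under $F$, so \eqref{eq:weak} applied to their $S$-sum gives
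\[
c^{d/\gamma} F(T)^{N/\gamma} \ge \binom{N}{N_1,\dots,N_M} \prod_{h=1}^M F(T_h)^{N_h/\gamma}.
\]
Summing over the at most $(N+1)^M$ choices of $(N_1,\dots,N_M)$,
\[
(N+1)^M c^{d/\gamma} F(T)^{N/\gamma} \ge \Bigl( \sum_{h=1}^M F(T_h)^{1/\gamma} \Bigr)^N .
\]
Take $N$th roots and let $N \to \infty$.
\end{proof}

\section{Edge exponents of spectral points}\label{sec:edge}

The goal of this section is the following inequality.

\begin{theorem}[Quadratic inequality]\label{thm:quad}
The edge exponents of any spectral point satisfy
\[
\sum_{1 \le i < j \le d} x_i x_j p_{ij} \le \frac{1}{4}(x_1 + \dots + x_d)^2 \qquad \text{for all } x_1,\dots,x_d \ge 0.
\]
\end{theorem}

\begin{example}[Flattenings]
For $\varnothing \ne S \subsetneq V$, the function $T \mapsto \rank(\flat_S(T))$ is a spectral point. It has $p_{ij} = 1$ if $S$ separates $i$ from $j$ and $p_{ij} = 0$ otherwise. In this case Theorem~\ref{thm:quad} is the inequality $\xi\eta \le (\xi+\eta)^2/4$ for $\xi = \sum_{i \in S} x_i$ and $\eta = \sum_{i \notin S} x_i$. In particular the constant $1/4$ is optimal.
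\end{example}

We will test $F$ on structure tensors of polynomial multiplication. Let $\mathbb{P}_k$ be the space of polynomials in $t$ of degree at most $k$. For $a \in \mathbb{N}_0^d$ write $|a| = a_1 + \dots + a_d$, and let $\delta_i \in \mathbb{N}_0^d$ be the $i$th unit vector. For $j \in V$, let $\mu_j(a)$ be the structure tensor of the multilinear map
\[
\prod_{i \ne j} \mathbb{P}_{a_i} \to \mathbb{P}_{|a| - a_j}, \qquad (f_i)_{i \ne j} \mapsto \prod_{i \ne j} f_i,
\]
with $\mathbb{P}_{a_i}^*$ placed at vertex $i \ne j$ and the output at vertex $j$. In monomial bases,
\[
\mu_j(a) = \sum_{0 \le u_i \le a_i,\; i \ne j} \Bigl( \bigotimes_{i \ne j} e_{u_i} \Bigr) \otimes e_{\sum_{i \ne j} u_i}.
\]
Note that $\mu_j(a)$ does not depend on $a_j$ and that $\mu_j(a) \le \mu_j(a+\delta_i)$. The product can be recovered from its values at $|a|+1$ points, and so
\begin{equation}\label{eq:interp}
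1 \le F\bigl(\mu_j(a)\bigr) \le \rank\bigl(\mu_j(a)\bigr) \le |a|+1.
\end{equation}
We will show that large edge exponents would force $F(\mu_j(a))$ to grow faster than this.

For the next two lemmas, fix vertices $i \ne j$ with $p = p_{ij} > 0$. Fix also the degrees $a_l$ for $l \ne i,j$, and let $m$ be their sum. For $h \in \mathbb{N}$, let $A(h)$ be $\mu_j(a)$ with $a_i = h-1$ and let $B(h)$ be $\mu_i(a)$ with $a_j = h-1$. Set
\[
P(h) \coloneqq F\bigl(A(h)\bigr)^{1/p}, \qquad Q(h) \coloneqq F\bigl(B(h)\bigr)^{1/p}.
\]

\begin{lemma}[Concavity]\label{lem:concave}
For all $h \ge 2$, we have $2P(h) \ge P(h-1) + P(h+1)$.
\end{lemma}
\begin{proof}
Regard $A(h)$ as a linear map that depends multilinearly on the polynomials $f_l$, $l \ne i,j$. It is multiplication by $f = \prod_{l \ne i,j} f_l$ from $\mathbb{P}_{h-1}$ to $\mathbb{P}_{h-1+m}$. Likewise $A(h) \boxtimes \GHZ_{\{i,j\}}(2)$ is multiplication by $f$ from $\mathbb{P}_{h-1}^{\oplus 2}$ to $\mathbb{P}_{h-1+m}^{\oplus 2}$. For $k \ge 1$ we have an exact sequence
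\[
0 \to \mathbb{P}_{k-1} \to \mathbb{P}_k^{\oplus 2} \to \mathbb{P}_{k+1} \to 0,
\]
with maps $g \mapsto (tg,-g)$ and $(g_0,g_1) \mapsto g_0 + t g_1$. Both maps commute with multiplication by $f$.

Split these sequences as vector spaces for $k = h-1$ and $k = h-1+m$. The source becomes $\mathbb{P}_{h-2} \oplus \mathbb{P}_{h}$ and the target becomes $\mathbb{P}_{h-2+m} \oplus \mathbb{P}_{h+m}$. Our tensor is then block triangular. Its diagonal blocks are $A(h-1)$ and $A(h+1)$, and its only other block maps $\mathbb{P}_h$ to $\mathbb{P}_{h-2+m}$. Give weight $1$ to $\mathbb{P}_h^*$ at vertex $i$, weight $-1$ to $\mathbb{P}_{h+m}$ at vertex $j$, and weight $0$ to everything else. The diagonal blocks have total weight $0$ and the other block has total weight $1$. So the component of weight zero is an $\{i,j\}$-sum of $A(h-1)$ and $A(h+1)$. By Lemma~\ref{lem:degen} and Theorem~\ref{thm:sum},
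\[
2^p F\bigl(A(h)\bigr) \ge \bigl(P(h-1) + P(h+1)\bigr)^p. \qedhere
\]
\end{proof}

\begin{lemma}[Cutting a band]\label{lem:cut}
Let $h, h', K \in \mathbb{N}$ and $\lambda = h + h' + m$. Then $P(K\lambda) \ge K\bigl(P(h) + Q(h')\bigr)$.
\end{lemma}
\begin{proof}
For $w \in \mathbb{Z}$, let $R_w$ be the sum of $\bigotimes_{l \ne i,j} e_{u_l}$ over all $0 \le u_l \le a_l$ with $\sum_l u_l = w$. Thus $R_w = 0$ unless $0 \le w \le m$. Writing $y$ for the index at vertex $i$ and $z$ for the index at vertex $j$, we have
\begin{equation}\label{eq:band}
A(h) = \sum_{0 \le y < h} \; \sum_{z \in \mathbb{Z}} e_y \otimes e_z \otimes R_{z-y}, \qquad
B(h') \cong \sum_{0 \le z < h'} \; \sum_{y \in \mathbb{Z}} e_y \otimes e_z \otimes R_{z-y}.
\end{equation}
For the second formula we have relabeled $(y,z)$ as $(h'-1-y, h'-1-z)$, which turns $R_{y-z}$ into $R_{z-y}$.

Partition the indices of $A(K\lambda)$ by means of the intervals
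\begin{align*}
Y_k &= [k\lambda,\; k\lambda + h), & Y'_k &= [k\lambda + h,\; (k+1)\lambda) && \text{at vertex $i$},\\
Z_k &= [k\lambda,\; k\lambda + h + m), & Z'_k &= [k\lambda + h + m,\; (k+1)\lambda) && \text{at vertex $j$},
\end{align*}
where $k \in \mathbb{N}_0$. In a nonzero term we have $0 \le z - y \le m$, and therefore
\begin{equation}\label{eq:blocks}
y \in Y_k \;\Longrightarrow\; z \in Z_k, \qquad z \in Z'_k \;\Longrightarrow\; y \in Y'_k .
\end{equation}
Give $e_y$ weight $1$ if $y$ lies in some $Y'_k$, give $e_z$ weight $-1$ if $z$ lies in some $Z'_k$, and give weight $0$ to everything else. By \eqref{eq:blocks}, no term has negative total weight. The terms of total weight zero are exactly those with $y \in Y_k$ and those with $z \in Z'_k$, for $k = 0,\dots,K-1$.

By \eqref{eq:band}, the terms with $y \in Y_k$ form a copy of $A(h)$, and as $Z'_k$ has length $h'$, those with $z \in Z'_k$ form a copy of $B(h')$. By \eqref{eq:blocks}, these $2K$ copies use pairwise disjoint sets of indices at both $i$ and $j$. They thus form an $\{i,j\}$-sum, and the claim follows from Lemma~\ref{lem:degen} and Theorem~\ref{thm:sum}.
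\end{proof}

\begin{proposition}[Growth along an edge]\label{prop:growth}
For all $a \in \mathbb{N}_0^d$ and $i \ne j$,
\[
\frac{F\bigl(\mu_j(a+\delta_i)\bigr)}{F\bigl(\mu_j(a)\bigr)} \cdot \frac{F\bigl(\mu_i(a+\delta_j)\bigr)}{F\bigl(\mu_i(a)\bigr)} \ge \biggl( \frac{|a|+4}{|a|+2} \biggr)^{2p_{ij}} .
\]
\end{proposition}
\begin{proof}
Both ratios on the left are at least $1$, so we may assume that $p = p_{ij} > 0$. Let $h = a_i + 1$ and $h' = a_j + 1$, so that $\lambda = h + h' + m = |a| + 2$. By Lemma~\ref{lem:concave}, the increments of $P$ are nonincreasing. Together with Lemma~\ref{lem:cut}, this gives
\[
K\bigl(P(h) + Q(h')\bigr) \le P(K\lambda) \le P(h) + (K\lambda - h)\bigl(P(h+1) - P(h)\bigr).
\]
Letting $K \to \infty$, and then interchanging the roles of $i$ and $j$, we obtain
\[
P(h+1) - P(h) \ge \frac{P(h) + Q(h')}{\lambda}, \qquad Q(h'+1) - Q(h') \ge \frac{P(h) + Q(h')}{\lambda}.
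\]
With $\rho = Q(h')/P(h)$, it follows that
\begin{align*}
\frac{P(h+1)}{P(h)} \cdot \frac{Q(h'+1)}{Q(h')}
&\ge \Bigl(1 + \frac{1+\rho}{\lambda}\Bigr)\Bigl(1 + \frac{1+\rho^{-1}}{\lambda}\Bigr) \\
&= 1 + (2 + \rho + \rho^{-1})\Bigl(\frac{1}{\lambda} + \frac{1}{\lambda^2}\Bigr) \ge \Bigl(1 + \frac{2}{\lambda}\Bigr)^2 .
\end{align*}
Now raise both sides to the power $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quad}]
By homogeneity we may assume that $x_1 + \dots + x_d = 1$. Let
\[
q \coloneqq \sum_{i<j} x_i x_j p_{ij}, \qquad \Phi(a) \coloneqq \sum_{j=1}^d x_j \log F\bigl(\mu_j(a)\bigr).
\]
By \eqref{eq:interp}, $\Phi(0) = 0$ and $\Phi(a) \le \log(|a|+1)$. Recall that $\mu_j(a + \delta_j) = \mu_j(a)$. Pairing the term $(i,j)$ with the term $(j,i)$ and applying Proposition~\ref{prop:growth},
\[
\sum_{i=1}^d x_i \bigl( \Phi(a + \delta_i) - \Phi(a) \bigr)
= \sum_{i \ne j} x_i x_j \log \frac{F\bigl(\mu_j(a+\delta_i)\bigr)}{F\bigl(\mu_j(a)\bigr)}
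\ge 2q \log \frac{|a|+4}{|a|+2}.
\]
The left side is an average. So for every $a$ there is an $i$ for which $\Phi(a+\delta_i) - \Phi(a)$ is at least the right side. Taking $N$ such steps from $0$, we reach an $a$ with $|a| = N$ and
\[
\log(N+1) \ge \Phi(a) \ge 2q \sum_{k=0}^{N-1} \log \frac{k+4}{k+2} = 2q \log \frac{(N+2)(N+3)}{6}.
\]
Dividing by $\log N$ and letting $N \to \infty$ gives $1 \ge 4q$.
\end{proof}

\section{Asymptotic rank is at most the square root of the ambient dimension}\label{sec:low}

We now turn to arbitrary tensors. Let $\dim \mathbb{V}_i = n_i$, $i = 1,\dots,d$. The first statement below is the observation behind \cite[Theorem~6.5]{YL}. Its use with varying centers follows \cite{Str88, BCK}.

\begin{proposition}[$K_d$-rank of Kronecker powers]\label{prop:star}
Let $T \in \mathbb{V}_1 \otimes \dots \otimes \mathbb{V}_d$ and $j \in V$. Then $T$ is a tensor network state on the star graph with center $j$ and weight $n_i$ on the edge $\{i,j\}$. Consequently $T^{\boxtimes d}$ is a tensor network state on $K_d$ with weight $n_i n_j$ on the edge $\{i,j\}$.
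\end{proposition}
\begin{proof}
The graph tensor of this star is $\sum_u \bigl(\bigotimes_{i \ne j} e_{u_i}\bigr) \otimes e_u$, where $u = (u_i)_{i \ne j}$ and $e_u$ is placed at $j$. Write $T = \sum_u \bigl(\bigotimes_{i \ne j} e_{u_i}\bigr) \otimes v_u$ with $v_u \in \mathbb{V}_j$ and send $e_u$ to $v_u$. For the second statement, take the Kronecker product over all $j$.
\end{proof}

\begin{theorem}[Square root bound]\label{thm:sqrt}
Every $T \in \mathbb{V}_1 \otimes \dots \otimes \mathbb{V}_d$ satisfies
\[
\arank(T) \le \sqrt{n_1 \cdots n_d}.
\]
\end{theorem}
\begin{proof}
Let $x_i = \log n_i$ and $X = x_1 + \dots + x_d$. We may assume that $T \ne 0$ and $X > 0$. By Proposition~\ref{prop:star} and \eqref{eq:omega}, every spectral point satisfies $\log F(T) \le \sum_{i} x_i p_{ij}$ for each $j \in V$. Averaging over $j$ with weights $x_j/X$ and applying Theorem~\ref{thm:quad},
\[
\log F(T) \le \frac{2}{X} \sum_{i<j} x_i x_j p_{ij} \le \frac{X}{2}.
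\]
The result follows from Theorem~\ref{thm:strassen}.
\end{proof}

\begin{corollary}[Asymptotic rank conjecture for generic tensors of even order]\label{cor:arc}
If some flattening $\flat_S(T)$ is an invertible square matrix, then
\[
\arank(T) = \rank\bigl(\flat_S(T)\bigr) = \sqrt{n_1 \cdots n_d}.
\]
In particular, if $d$ is even, then the maximal asymptotic rank in $(\mathbb{C}^n)^{\otimes d}$ is $n^{d/2}$, and it is attained on a Zariski open dense subset.
\end{corollary}
\begin{proof}
Combine Theorem~\ref{thm:sqrt} with \eqref{eq:flat}. For $|S| = d/2$, the determinant of $\flat_S(T)$ is a nonzero polynomial on $(\mathbb{C}^n)^{\otimes d}$.
\end{proof}

\begin{example}[Operators on a bipartite space]
An invertible operator on $\mathbb{C}^m \otimes \mathbb{C}^n$ is a $4$-tensor in $\mathbb{C}^{m \times n \times m \times n}$. By Corollary~\ref{cor:arc} its asymptotic rank is $mn$, the same as that of the identity operator. For comparison, a dimension count shows that when $m = n$ almost all such operators have tensor rank at least $n^3/4$.
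\end{example}

The bound also applies to arithmetic complexity, for which \cite{BCK} obtained the exponent $d/2+1$ for general $d$.

\begin{corollary}[Evaluating Kronecker powers]
Let $T \in (\mathbb{C}^n)^{\otimes d}$, $n \ge 2$, and $\varepsilon > 0$. The $d$-linear form $T^{\boxtimes N}$ can be evaluated with $O(n^{(d/2+\varepsilon)N})$ arithmetic operations.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:sqrt}, some $T^{\boxtimes k}$ is a sum of $R$ decomposable tensors, where $n^k \le R \le n^{(d+\varepsilon)k/2}$ and zero terms are allowed. To evaluate $T^{\boxtimes kl}$, apply to each argument the $l$th Kronecker power of an $R \times n^k$ matrix, multiply the $d$ results entrywise, and add up the entries. Applying the Kronecker factors one after another, this takes $O(lR^l)$ operations. For general $N$, take $l = \lceil N/k \rceil$ and pad the arguments with zeros.
\end{proof}

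\section{Complete graph tensor network states}\label{sec:ctns}

\begin{theorem}[Exponent of \textsc{ctns}]\label{thm:Kd}
For every $d \ge 2$,
\[
\lfloor d^2/4 \rfloor \le \omega(K_d) \le d^2/4 .
\]
In particular $\omega(K_d) = d^2/4$ for even $d$. The exponent per edge $\omega(K_d)/\binom{d}{2}$ is at most $5/8$ for all $d \ge 5$ and tends to $1/2$ as $d \to \infty$.
\end{theorem}
\begin{proof}
The lower bound is \eqref{eq:maxcut}. The upper bound follows from \eqref{eq:omega} and Theorem~\ref{thm:quad} with $x_1 = \dots = x_d = 1$. The exponent per edge thus lies between $1/2$ and $d/(2d-2)$.
\end{proof}

So every graph that lies between the complete bipartite graph $K_{m,m}$ and $K_{2m}$ has exponent exactly $m^2$. The $m(m-1)$ edges within the two halves come for free. We may also glue complete graphs together.

\begin{corollary}[Unions of complete graphs]\label{cor:union}
Let $G$ be an edge-disjoint union of complete graphs on vertex sets $S_1,\dots,S_k$. Suppose that some $S \subseteq V$ contains exactly half of each $S_l$. Then
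\[
\omega(G) = \maxcut(G) = \tfrac14 \bigl(|S_1|^2 + \dots + |S_k|^2\bigr).
\]
\end{corollary}
\begin{proof}
The right side is the number of edges that leave $S$, so it is at most $\maxcut(G) \le \omega(G)$. For the reverse inequality, apply Theorem~\ref{thm:quad} to the indicator vector of each $S_l$ and add the results.
\end{proof}

\begin{example}[Checkerboard and pyrochlore lattices]
Let $G = (V,E)$ be the line graph of a connected simple $4$-regular graph $H$. Periodic checkerboard and pyrochlore lattices are of this kind. Then $G$ is an edge-disjoint union of copies of $K_4$, one for each vertex of $H$. As $H$ has an even number of edges, we may take $S$ to consist of every second edge of an Euler tour of $H$. Corollary~\ref{cor:union} gives $\omega(G) = \frac23 |E|$.
\end{example}

\section{Matrix product states}\label{sec:mps}

The graph tensor $T_{C_d}(r)$ is the trace of a product of $d$ matrices of size $r \times r$. For even $d$ we have $\omega(C_d) = d$ by \eqref{eq:maxcut}, so only odd $d$ is of interest. A long cycle contains no triangles, let alone larger complete graphs. Nevertheless we may bring Theorem~\ref{thm:quad} to bear by changing the graph.

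\begin{lemma}[Odd cycles]\label{lem:cycle}
Let $C$ be a cycle of odd length $\ell \ge 3$ on some of the vertices in $V$. Then the edge exponents of any spectral point satisfy $\sum_{e \in C} p_e \le \ell^2/(\ell+1)$.
\end{lemma}
\begin{proof}
For distinct $i,j,v$, contracting the two factors at $v$ shows that
\[
\GHZ_{\{i,j\}}(2) \le \GHZ_{\{i,v\}}(2) \boxtimes \GHZ_{\{v,j\}}(2).
\]
Hence $p_{ij} \le p_{iv} + p_{vj}$, and this also holds trivially when $v \in \{i,j\}$.

Label the vertices of $C$ in cyclic order by $\mathbb{Z}/\ell$ and fix one of them, $v$. Consider the $(\ell+1)/2$ edges $\{v+k, v+k+1\}$ with $k = 0,2,4,\dots,\ell-1$. Each vertex of $C$ other than $v$ lies on exactly one of these. Therefore
\[
\sum_{k = 0,2,\dots,\ell-1} p_{v+k,\,v+k+1} \le \sum_{i \in \mathbb{Z}/\ell} p_{iv}.
\]
Now sum over $v$. On the left each edge of $C$ occurs $(\ell+1)/2$ times, and on the right each pair of vertices of $C$ occurs twice. By Theorem~\ref{thm:quad} for the indicator vector of the vertices of $C$,
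\[
\frac{\ell+1}{2} \sum_{e \in C} p_e \le 2 \cdot \frac{\ell^2}{4}. \qedhere
\]
\end{proof}

\begin{theorem}[Exponent of \textsc{mps}]\label{thm:Cd}
For every odd $d \ge 3$,
\[
d - 1 \le \omega(C_d) \le d - 1 + \frac{1}{d+1}.
\]
\end{theorem}
\begin{proof}
The lower bound is \eqref{eq:maxcut}. The upper bound equals $d^2/(d+1)$ and follows from \eqref{eq:omega} and Lemma~\ref{lem:cycle}.
\end{proof}

For example, $4 \le \omega(C_5) \le 25/6$. The same lemma controls all planar tensor networks. We use the fact that planar graphs are \emph{weakly bipartite} (see \cite{Guenin}): if $G = (V,E)$ is planar and $y \in [0,\infty)^E$ satisfies $\sum_{e \in C} y_e \ge 1$ for every odd cycle $C$, then $\sum_{e \in E} y_e \ge |E| - \maxcut(G)$.

\begin{corollary}[Planar tensor networks]
Let $G = (V,E)$ be a planar graph in which every odd cycle has length at least $\ell \ge 3$. Then
\[
\maxcut(G) \le \omega(G) \le \maxcut(G) + \frac{|E| - \maxcut(G)}{\ell+1}.
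\]
\end{corollary}
\begin{proof}
By Lemma~\ref{lem:cycle}, an odd cycle $C$ of length $k \ge \ell$ has $\sum_{e \in C} (1 - p_e) \ge k/(k+1) \ge \ell/(\ell+1)$. Taking $y_e = (1-p_e)(\ell+1)/\ell$, we get
\[
|E| - \sum_{e \in E} p_e \ge \frac{\ell}{\ell+1}\bigl(|E| - \maxcut(G)\bigr).
\]
Now apply \eqref{eq:omega} and \eqref{eq:maxcut}.
\end{proof}

\section{Conclusion}

The freedom to choose a graph, which in \cite{YL} serves to find ranks smaller than tensor rank, also gives sharp information about tensor rank itself. Passing from stars to complete graphs, we have found the maximal asymptotic rank of $n \times \dots \times n$ tensors and the exponent of the complete graph in every even order.

Two things are left open. In odd order there remains a gap of $1/2$ in the exponent for general tensors and of $1/4$ for $K_d$. Closing it will need a further inequality, since the constant values $p_{ij} = d/(2d-2)$ satisfy both Theorem~\ref{thm:quad} and the triangle inequality. In even order we have proved the asymptotic rank conjecture for generic tensors but not for all of them. The full statement for any one order $d \ge 3$ would imply that $\omega = 2$.

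\subsection*{A word about other fields}
We have worked over $\mathbb{C}$, but our bounds on asymptotic rank hold over every field. Theorem~\ref{thm:strassen} is valid over any field. Over an algebraically closed field, the only step that involves the characteristic is \eqref{eq:fourier}, which requires $m$ to be prime to it. In the proof of Lemma~\ref{lem:vertex} we may arrange this by using $L+1$ in place of $L$, and $\GHZ_S(M-1)$ in place of $\GHZ_S(M)$, where necessary. This changes only the constant $c$.

Over an arbitrary field, a rank decomposition of $T^{\boxtimes N}$ over the algebraic closure is defined over an extension of some finite degree $k$, and so are all its Kronecker powers. Expanding the vectors in a basis of this extension and projecting onto the ground field multiplies the number of terms by at most $k^d$. This factor does not depend on the power, and so it has no effect on asymptotic rank.

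\end{document}
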